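\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref, a4wide}

\newtheorem{teor}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Quest}{Question}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\wM}{\widetilde{M}}

\begin{document}

\title[Orderability and the curl operator]{Left-orderable groups and the spectrum of the curl operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a spectral obstruction to left-orderability. If the fundamental group of a closed Riemannian manifold with $b_1=0$ has a non-trivial left-orderable quotient, then the first eigenvalue on coexact $1$-forms is at most the square of the volume entropy. In dimension three, the same bound holds for the product of the positive and negative spectral gaps of the curl operator. Both inequalities are sharp, and neither involves a curvature hypothesis. Together with an estimate for the Seiberg-Witten equations, this proves the $L$-space conjecture for the hyperbolic rational homology spheres for which the product exceeds $4$.
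\end{abstract}
\maketitle

A group is \textit{left-orderable} if it has a total order invariant under left multiplication. In three-dimensional topology, this notion owes much of its prominence to the \textit{$L$-space conjecture} \cite{BGW}, \cite{Juh}. It asserts that three conditions on an irreducible rational homology sphere $Y$ are equivalent: $Y$ is not an $L$-space, $Y$ carries a coorientable taut foliation, and $\pi_1(Y)$ is non-trivial and left-orderable. The conjecture is known for graph manifolds \cite{BC}, \cite{HRRW}. For hyperbolic manifolds, non-orderability is usually proved by a combinatorial analysis of the group, one manifold or one family at a time (see for example \cite{CD}, \cite{Dun}, \cite{CLS}).

On the Floer theoretic side there is a geometric test. Lin and Lipnowski \cite{LL}, refining \cite{Lin}, showed that a hyperbolic rational homology sphere is an $L$-space if the first eigenvalue $\lambda_1^*$ of the Laplacian on coexact $1$-forms exceeds $2$. The conjecture therefore predicts that this eigenvalue also constrains the orderings of the fundamental group. One can ask about this on any Riemannian manifold.

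\begin{Quest}
Does a large spectral gap on coexact $1$-forms prevent the fundamental group from being left-orderable? If so, how large must the gap be?
\end{Quest}

We answer this in every dimension in terms of the \textit{volume entropy}
\begin{equation*}
h=\lim_{R\to\infty}\frac1R\log\vol\, B(o,R),
\end{equation*}
where $B(o,R)$ is a ball in the universal cover. On an oriented three-manifold our answer is finer. There, the Laplacian on coexact $1$-forms is the square of the curl operator $\ast d$. We write $\mu_+$ for the least positive eigenvalue of $\ast d$ and $-\mu_-$ for its greatest negative eigenvalue, so that
\begin{equation*}
\lambda_1^*=\min(\mu_+,\mu_-)^2\leq\mu_+\mu_-.
\end{equation*}

\begin{teor}\label{Thm1}
Let $M$ be a closed connected Riemannian manifold with $b_1(M)=0$. If $\pi_1(M)$ has a non-trivial left-orderable quotient, then
\begin{equation*}
\lambda_1^*\leq h^2.
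\end{equation*}
If in addition $M$ is oriented and three-dimensional, then $\mu_+\mu_-\leq h^2$.
\end{teor}

The hypothesis on the group cannot be dropped: the flat Hantzsche-Wendt manifold has $b_1=0$ and $h=0$. The constants cannot be improved either.

\begin{teor}\label{Thm2}
The Brieskorn sphere $\Sigma(2,3,7)$, whose fundamental group is left-orderable, has metrics $g_b$, for $1/3\leq b\leq 1$, with
\begin{equation*}
h=1,\qquad \mu_+=b,\qquad \mu_-=1/b.
\end{equation*}
The inequality $\lambda_1^*\leq h^2$ of Theorem \ref{Thm1} is attained in dimension $3$ and in every dimension at least $5$.
\end{teor}

\begin{remark}
Theorem \ref{Thm1} resembles Brooks's bound $h^2/4$ for the bottom of the spectrum on functions \cite{Bro}. That bound concerns the universal cover and holds for every group, whereas ours concerns the compact manifold. We know of no earlier inequality relating orderability to the spectrum on forms.
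\end{remark}

A hyperbolic three-manifold has $h=2$, and we obtain the following application.

\begin{teor}\label{Thm3}
Let $Y$ be a hyperbolic rational homology three-sphere.
\begin{enumerate}
\item[(a)] If $\mu_+\mu_->4$, then $\pi_1(Y)$ has no non-trivial left-orderable quotient.
\item[(b)] If $\mu_+\mu_->2$, then $Y$ is an $L$-space.
\end{enumerate}
In particular, the $L$-space conjecture holds for $Y$ whenever $\mu_+\mu_->4$.
\end{teor}

Part (b) is proved by adding a mass term to the argument of \cite{LL}.

\begin{remark}\label{short}
Although Theorem \ref{Thm1} is optimal among Riemannian metrics, it does not give everything that the conjecture predicts for hyperbolic ones. The predicted threshold in (a) is at most $2$, and we reach only $4$. See \S\ref{scope}.
\end{remark}

The proof of Theorem \ref{Thm1} uses no gauge theory. It rests on the following existence result, which needs no assumption on $b_1$.

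\begin{teor}\label{Thm4}
Let $M$ be a closed connected Riemannian manifold whose fundamental group acts non-trivially on $\R$ by increasing homeomorphisms. For every $s>h$ there are a non-zero $1$-form $\alpha\in L^2$ and a measurable $1$-form $\omega$ on $M$ with $|\omega|\leq s$ such that, as distributions,
\begin{equation*}
d^*\alpha=0\qquad\text{and}\qquad d\alpha=\omega\wedge\alpha.
\end{equation*}
\end{teor}

Let us indicate where these equations come from. The action defines a flat bundle over $M$ with fiber $\R$.
\begin{itemize}
\item A Poincar\'e series with exponent $s$ gives a measure on each fiber, and parallel transport distorts these measures at rate at most $s$. Differentiating a section and measuring the result in this way produces a form $\alpha$ with $d\alpha=\omega\wedge\alpha$. This form vanishes only if the section is flat.
\item The condition $d^*\alpha=0$ is a scalar elliptic equation for the section, with a bounded Lipschitz nonlinearity. It can be solved by a fixed point theorem, even though the action is only continuous.
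\end{itemize}
The Rayleigh quotient of $\alpha$ is then at most $s^2$. The refinement in dimension three holds because $\alpha\wedge d\alpha=0$, which forces $\alpha$ to involve eigenforms of both signs.

\vspace{0.3cm}
\textit{Plan of the paper.} Background on orderings and on the curl operator is collected in \S\ref{background}. Theorems \ref{Thm4} and \ref{Thm1} are proved in \S\ref{construction}, with one local computation deferred to Appendix \ref{local}. Theorem \ref{Thm3} is proved in \S\ref{SW} and Theorem \ref{Thm2} in \S\ref{examples}. In \S\ref{scope} we describe what the method leaves open.

\section{Orderable groups and coexact $1$-forms}\label{background}

\subsection{Actions on the line.}
A countable group is left-orderable if and only if it acts faithfully on $\R$ by increasing homeomorphisms \cite[Theorem 6.8]{Ghy}. Hence $\Gamma=\pi_1(M)$ has a non-trivial left-orderable quotient exactly when it has a non-trivial action of this kind. Each component of the complement of the set of global fixed points is an invariant open interval. Restricting to one of them, we may and will assume that the action has \textit{no global fixed point}. We extend it to $\overline{\R}=[-\infty,+\infty]$ by fixing the endpoints.

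\subsection{The curl operator.}
Throughout, $\|\cdot\|$ is the $L^2$ norm and $\Delta$ is the non-negative Laplacian. If $b_1(M)=0$, the Hodge theorem shows that every coclosed $1$-form is coexact. If moreover $M$ is an oriented three-manifold, the coclosed $L^2$ $1$-forms have an orthonormal basis of smooth forms $\epsilon_j$ with $\ast d\epsilon_j=\mu_j\epsilon_j$. The $\mu_j$ are real and non-zero, have no finite accumulation point, and take both signs \cite{Bar}.

\begin{lemma}\label{rayleigh}
Suppose $b_1(M)=0$, and let $\alpha\in L^2$ be a $1$-form with $d^*\alpha=0$ and $d\alpha\in L^2$. Then $\|d\alpha\|^2\geq\lambda_1^*\|\alpha\|^2$. If $M$ is an oriented three-manifold, then
\begin{equation*}
\|d\alpha\|^2+(\mu_--\mu_+)\int_M\alpha\wedge d\alpha\;\geq\;\mu_+\mu_-\|\alpha\|^2.
\end{equation*}
\end{lemma}
\begin{proof}
Since $d+d^*$ is elliptic, $\alpha$ lies in $W^{1,2}$, and the first inequality is the variational characterization of $\lambda_1^*$. For the second, write $\alpha=\sum a_j\epsilon_j$. Integration by parts gives $\ast d\alpha=\sum\mu_ja_j\epsilon_j$. The difference of the two sides is therefore
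\begin{equation*}
\sum_j(\mu_j-\mu_+)(\mu_j+\mu_-)a_j^2.
\end{equation*}
Every term is non-negative, because no $\mu_j$ lies in $(-\mu_-,\mu_+)$.
\end{proof}

\section{From actions on the line to integrable forms}\label{construction}

In this section $\Gamma=\pi_1(M)$ acts on $\R$ without global fixed points, $\wM$ is the universal cover with base point $o$, and $s>h$ is fixed. We identify objects on $M$ with $\Gamma$-invariant objects on $\wM$.

\subsection{A coordinate on the fibers.}
The averaging below is the device by which Deroin, Kleptsyn and Navas conjugate one-dimensional actions to Lipschitz ones \cite{DKN}, with weights that now depend on a point of $\wM$. The use of such a family of measures to do differential geometry on a flat bundle goes back to Thurston's treatment of the Milnor-Wood inequality by harmonic measures (see \cite[Chapter 2]{Cal}).

\begin{lemma}\label{weight}
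There is a smooth function $k:\wM\to(0,\infty)$ with $|dk|\leq sk$ such that $\sum_{\gamma\in\Gamma}k(\gamma^{-1}x)$ converges locally uniformly.
\end{lemma}
\begin{proof}
Choose $s'\in(h,s)$. A Lipschitz function on a Riemannian manifold can be uniformly approximated by smooth functions, with an arbitrarily small increase of the Lipschitz constant \cite{AFLR}. So there is a smooth $r$ with $|r-d(o,\cdot)|\leq1$ and $|dr|\leq s/s'$. Set $k=e^{-s'r}$. The number of points of $\Gamma o$ in $B(o,R)$ is at most a constant times $\vol\,B(o,R+1)$. Since $s'>h$, the series converges locally uniformly.
\end{proof}

Fix an increasing homeomorphism $\varphi:\overline{\R}\to[0,1]$, and put $k_\gamma(x)=k(\gamma^{-1}x)$ and $\varphi_\gamma(t)=\varphi(\gamma^{-1}t)$. Define
\begin{equation*}
F(x,t)=\sum_{\gamma\in\Gamma}k_\gamma(x)\varphi_\gamma(t),\qquad Z(x)=F(x,+\infty)=\sum_{\gamma\in\Gamma}k_\gamma(x).
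\end{equation*}
By Lemma \ref{weight}, both $F$ and $d_xF=\sum\varphi_\gamma\,dk_\gamma$ are continuous on $\wM\times\overline{\R}$. Reindexing the sum gives $F(\gamma x,\gamma t)=F(x,t)$, so $Z$ is a positive $C^1$ function on $M$. For each $x$, the map $F(x,\cdot)$ is an increasing homeomorphism from $\overline{\R}$ to $[0,Z(x)]$. Thus $(x,t)\mapsto(x,F(x,t))$ is a proper continuous bijection, hence a homeomorphism, onto $\{(x,v):0\leq v\leq Z(x)\}$.

All the $\varphi_\gamma$ are increasing. Consequently, for $t\leq t'$,
\begin{equation}\label{key}
|d_xF(x,t')-d_xF(x,t)|\leq\sum_\gamma\big(\varphi_\gamma(t')-\varphi_\gamma(t)\big)|dk_\gamma|\leq s\big(F(x,t')-F(x,t)\big).
\end{equation}
We use $v=F(x,t)$ as a coordinate on the fiber over $x$. Define a covector $a(x,v)$ at $x$, for every $v\in\R$, by
\begin{equation*}
a(x,v)=\begin{cases}0&\text{if }v\leq0,\\ d_xF(x,t)&\text{if }v=F(x,t),\\ dZ(x)&\text{if }v\geq Z(x).\end{cases}
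\end{equation*}
This is continuous and $\Gamma$-invariant, so it descends to $M\times\R$. By \eqref{key},
\begin{equation}\label{lip}
|a(x,v)-a(x,v')|\leq s|v-v'|,\qquad |a(x,v)|\leq s\max Z.
\end{equation}

A continuous function $u$ on $M$ with $0\leq u\leq Z$ determines a continuous equivariant map $\sigma:\wM\to\overline{\R}$ through
\begin{equation}\label{section}
F(x,\sigma(x))=u(x).
\end{equation}
The form $du-a(\cdot,u)$ plays the role of the derivative of $\sigma$. The next statement, proved in Appendix \ref{local}, makes this precise.

\begin{prop}\label{frobenius}
Let $u\in W^{1,2}(M)$ be continuous with $0\leq u\leq Z$, and set $\alpha=du-a(\cdot,u)$.
\begin{enumerate}
\item[(i)] There is a measurable $1$-form $\omega$ with $|\omega|\leq s$ such that $d\alpha=\omega\wedge\alpha$ as distributions.
\item[(ii)] If $\alpha=0$, then $\sigma$ is constant.
\end{enumerate}
\end{prop}

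\subsection{Choosing the section.}
We now look for $u$ such that $\alpha$ is coclosed. The functions $u=0$ and $u=Z$ are solutions with $\alpha=0$, and we avoid them by prescribing the integral of $u$. Equations of this type arise as cell problems for viscous conservation laws \cite{Dal}. The logarithmic estimate in the next lemma is standard for convection-diffusion equations (compare \cite{DV}).

\begin{lemma}\label{sign}
Let $w\in W^{1,2}(M)$ be continuous, and let $\beta$ be a measurable $1$-form with $|\beta|\leq s$. If $d^*(dw-w\beta)=0$ and $\int_Mw>0$, then $w\geq0$.
\end{lemma}
\begin{proof}
Let $w^+=\max(w,0)$ and, for $\varepsilon>0$, let $\ell_\varepsilon=\log(1+w^+/\varepsilon)$. Test the equation against $w^+/(w^++\varepsilon)$, whose differential is $\varepsilon(w^++\varepsilon)^{-2}dw^+$. After dividing by $\varepsilon$, we get
\begin{equation*}
\int_M|d\ell_\varepsilon|^2=\int_M\frac{w^+}{w^++\varepsilon}\langle\beta,d\ell_\varepsilon\rangle\leq s\,\vol(M)^{1/2}\|d\ell_\varepsilon\|.
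\end{equation*}
So $\|d\ell_\varepsilon\|$ is bounded independently of $\varepsilon$. If $w$ were negative somewhere, all the $\ell_\varepsilon$ would vanish on a fixed non-empty open set. As $M$ is connected, the Poincar\'e inequality would then bound $\|\ell_\varepsilon\|$. This is impossible, because $\ell_\varepsilon$ increases to $+\infty$ on the non-empty open set $\{w>0\}$ as $\varepsilon\to0$.
\end{proof}

\begin{prop}\label{solution}
There is a continuous $u\in W^{1,2}(M)$ such that
\begin{equation*}
d^*\big(du-a(\cdot,u)\big)=0,\qquad\int_Mu=\frac12\int_MZ,\qquad 0\leq u\leq Z.
\end{equation*}
\end{prop}
\begin{proof}
Fix $p>\max(2,\dim M)$. For $v\in C^0(M)$, let $Tv$ be the unique solution of
\begin{equation*}
\Delta(Tv)=d^*a(\cdot,v),\qquad\int_MTv=\frac12\int_MZ.
\end{equation*}
The $L^p$ estimates for the Laplacian and \eqref{lip} give a constant $C$ with
\begin{equation*}
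\|Tv\|_{W^{1,p}}\leq C,\qquad\|Tv-Tv'\|_{W^{1,p}}\leq C\|v-v'\|_{C^0}
\end{equation*}
for all $v,v'$. The inclusion $W^{1,p}\subset C^0$ is compact, so $T$ is a continuous self-map of $C^0(M)$ with relatively compact image. By Schauder's theorem it has a fixed point $u$, which satisfies the first two conditions.

Put $\alpha=du-a(\cdot,u)$. Since $a(\cdot,0)=0$ and $a(\cdot,Z)=dZ$, the Lipschitz bound \eqref{lip} allows us to write
\begin{equation*}
a(\cdot,u)=u\beta_0,\qquad dZ-a(\cdot,u)=(Z-u)\beta_1
\end{equation*}
with $\beta_0,\beta_1$ measurable and of norm at most $s$. Then
\begin{equation*}
du-u\beta_0=\alpha,\qquad d(Z-u)-(Z-u)\beta_1=-\alpha.
\end{equation*}
Both forms are coclosed, and both $u$ and $Z-u$ have positive integral. Lemma \ref{sign} shows that $u\geq0$ and $Z-u\geq0$.
\end{proof}

\subsection{Proofs of Theorems \ref{Thm4} and \ref{Thm1}.}

\begin{proof}[Proof of Theorem \ref{Thm4}]
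Take $u$ from Proposition \ref{solution} and set $\alpha=du-a(\cdot,u)$. This form is coclosed, and Proposition \ref{frobenius}(i) provides $\omega$. Suppose that $\alpha=0$. By Proposition \ref{frobenius}(ii) the equivariant map $\sigma$ is constant, so its value is fixed by $\Gamma$ and equals $-\infty$ or $+\infty$. Then $u=0$ or $u=Z$, contradicting $\int u=\frac12\int Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $s>h$, and let $\alpha$ be as in Theorem \ref{Thm4}. Almost everywhere we have $|d\alpha|\leq s|\alpha|$ and $\alpha\wedge d\alpha=\alpha\wedge\omega\wedge\alpha=0$. Since $\alpha\neq0$, Lemma \ref{rayleigh} gives $\lambda_1^*\leq s^2$, and $\mu_+\mu_-\leq s^2$ in the oriented three-dimensional case. Now let $s$ decrease to $h$.
\end{proof}

\begin{remark}
We never used that $\wM$ is simply connected. The same proof bounds $\lambda_1^*$ and $\mu_+\mu_-$ by the squared growth rate of any regular cover whose deck group is non-trivial and left-orderable.
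\end{remark}

The lifting argument of Calegari and Dunfield \cite{CD} gives a version for the circle.

\begin{cor}
Let $Y$ be a Riemannian rational homology three-sphere. Suppose that every finite cyclic cover of $Y$, including $Y$ itself, has $b_1=0$ and $\mu_+\mu_->h^2$. Then every homomorphism $\pi_1(Y)\to\mathrm{Homeo}^+(S^1)$ has finite image.
\end{cor}
\begin{proof}
Let $\Gamma=\pi_1(Y)$. The group $H^2(\Gamma;\Q)$ injects into $H^2(Y;\Q)=0$, so the Euler class of the action is the Bockstein of a homomorphism $\chi:\Gamma\to\Q/\Z$. It therefore vanishes on $\ker\chi$, and the action of $\ker\chi$ lifts to $\R$. This subgroup defines a finite cyclic cover, which has the same entropy as $Y$. By Theorem \ref{Thm1} the lifted action is trivial.
\end{proof}

\section{The Seiberg-Witten equations with a mass term}\label{SW}

Let $Y$ be a hyperbolic rational homology sphere with a spin$^c$ structure. We use the conventions of \cite{KM}. In particular, Clifford multiplication $\rho$ by an oriented orthonormal frame $e_1,e_2,e_3$ is given, in a suitable unitary basis of spinors, by
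\begin{equation*}
\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\begin{pmatrix}0&i\\i&0\end{pmatrix}.
\end{equation*}
For $m\in\R$, subtracting $\frac m2\|\Psi\|^2$ from the Chern-Simons-Dirac functional is a tame perturbation; it is the one used for flat manifolds in \cite[\S37]{KM}. The critical points $(B,\Psi)$ of the perturbed functional solve
\begin{equation}\label{massive}
\tfrac12\rho(F_{B^t})=(\Psi\Psi^*)_0,\qquad D_B\Psi=m\Psi.
\end{equation}
Define a real $1$-form $\eta$ by $\rho(-i\eta)=(\Psi\Psi^*)_0$. Then $|\Psi|^4=4|\eta|^2$, and $\eta$ is coclosed by the first equation and the Bianchi identity. For $m=0$, the following estimate and its proof are due to Lin and Lipnowski \cite[\S1]{LL}. The point for general $m$ is that the terms quadratic in $m$ cancel.

\begin{prop}\label{SWest}
Every solution of \eqref{massive} satisfies
\begin{equation*}
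\frac14\int_Y|\Psi|^6+\|d\eta\|^2+2m\int_Y\eta\wedge d\eta-2\|\eta\|^2\leq0.
\end{equation*}
\end{prop}
\begin{proof}
Work at a point, in frames for $TY$ and the spinor bundle whose covariant derivatives vanish there. Writing $\Psi=(z,w)$, we have
\begin{equation*}
\eta=\tfrac12(|z|^2-|w|^2)e^1-\mathrm{Im}(\bar zw)e^2+\mathrm{Re}(\bar zw)e^3.
\end{equation*}
Set $j=\mathrm{Im}(\bar z\nabla z+\bar w\nabla w)$. Then
\begin{equation}\label{pointwise}
|\nabla\eta|^2+|j|^2=|\bar z\nabla z-w\overline{\nabla w}|^2+|\bar z\nabla w+w\overline{\nabla z}|^2=|\Psi|^2|\nabla_B\Psi|^2.
\end{equation}
The Dirac equation reads
\begin{equation*}
i\nabla_1z-\nabla_2w+i\nabla_3w=mz,\qquad-i\nabla_1w+\nabla_2z+i\nabla_3z=mw.
\end{equation*}
Hence
\begin{align*}
d\eta(e_1,e_2)&=\mathrm{Re}\big(\bar z(i\nabla_1w-\nabla_2z)\big)+\mathrm{Re}\big(\bar w(\nabla_2w-i\nabla_1z)\big)\\
&=\mathrm{Re}\big(\bar z(i\nabla_3z-mw)\big)+\mathrm{Re}\big(\bar w(i\nabla_3w-mz)\big)\\
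&=-j(e_3)-2m\,\eta(e_3).
\end{align*}
As $e_3$ can be any unit vector, $j=-(\ast d\eta+2m\eta)$. Since $\eta$ is coclosed and $\mathrm{Ric}=-2$, Bochner's formula gives $\|\nabla\eta\|^2=\|d\eta\|^2+2\|\eta\|^2$. Integrating \eqref{pointwise}, we find
\begin{equation}\label{integrated}
\int_Y|\Psi|^2|\nabla_B\Psi|^2=2\|d\eta\|^2+4m\int_Y\eta\wedge d\eta+(2+4m^2)\|\eta\|^2.
\end{equation}
The scalar curvature is $-6$, so the Lichnerowicz formula and \eqref{massive} yield
\begin{equation*}
\Delta|\Psi|^2=(2m^2+3)|\Psi|^2-|\Psi|^4-2|\nabla_B\Psi|^2.
\end{equation*}
Because $\int|\Psi|^2\Delta|\Psi|^2\geq0$, it follows that
\begin{equation*}
\int_Y|\Psi|^6+2\int_Y|\Psi|^2|\nabla_B\Psi|^2\leq(8m^2+12)\|\eta\|^2.
\end{equation*}
Substitute \eqref{integrated} and divide by $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Part (a) is Theorem \ref{Thm1} with $h=2$.

For (b), let $q_m(\mu)=\mu^2+2m\mu-2$. When $2m=\mu_--\mu_+$, this polynomial takes the positive value $\mu_+\mu_--2$ at both $\mu_+$ and $-\mu_-$. These two values remain positive for nearby $m$. There are finitely many spin$^c$ structures, and each has a unique reducible solution $(B_0,0)$ up to gauge. So we can choose such an $m$ outside the spectra of all the operators $D_{B_0}$.

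The polynomial $q_m$ is convex and $q_m(0)<0$, so it is positive at every $\mu_j$. If $\eta=\sum a_j\epsilon_j$, Proposition \ref{SWest} says that
\begin{equation*}
\frac14\int_Y|\Psi|^6+\sum_jq_m(\mu_j)a_j^2\leq0.
\end{equation*}
Hence every solution of \eqref{massive} has $\Psi=0$.

The same holds after adding a sufficiently small perturbation to achieve transversality. Otherwise, there would be irreducible solutions for a sequence of perturbations tending to zero. By compactness \cite[\S10.7]{KM}, a subsequence would converge modulo gauge to a solution of \eqref{massive}, necessarily $(B_0,0)$. The spinors, normalized in $L^2$, would then subconverge to a non-zero element of $\ker(D_{B_0}-m)$, contrary to the choice of $m$. A rational homology sphere with no irreducible critical points has vanishing reduced monopole Floer homology \cite[\S36.1]{KM}, so $Y$ is an $L$-space.

Finally, an $L$-space has no coorientable taut foliation, by \cite[Theorem 2.1]{KMOS} (see \cite{Bow}, \cite{KR} for foliations of low regularity). So when $\mu_+\mu_->4$, all three conditions in the $L$-space conjecture fail, and the conjecture holds for $Y$.
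\end{proof}

\section{Examples}\label{examples}

\subsection{The Brieskorn sphere $\Sigma(2,3,7)$.}
Let $\Lambda\subset\mathrm{PSL}_2(\R)$ be the $(2,3,7)$ triangle group and $O=\Lambda\backslash\mathbb{H}^2$. The unit tangent bundle $Y=\Lambda\backslash\mathrm{PSL}_2(\R)$ is the homology sphere $\Sigma(2,3,7)$ \cite{Mil}. Its fundamental group is a subgroup of the universal cover of $\mathrm{PSL}_2(\R)$, and so acts faithfully on $\R$ by increasing homeomorphisms.

Let $(x,y)$ be upper half-plane coordinates and $t\in\R/2\pi\Z$ the angle of a unit vector. The formulas
\begin{equation*}
e^1+ie^2=e^{-it}\,\frac{dx+i\,dy}{y},\qquad\theta=dt+\frac{dx}{y}
\end{equation*}
define a left-invariant coframe, with
\begin{equation*}
de^1=\theta\wedge e^2,\qquad de^2=-\theta\wedge e^1,\qquad d\theta=e^1\wedge e^2.
\end{equation*}
For $1/3\leq b\leq1$, let $g_b$ be the metric on $Y$ for which $e^1,e^2,e^3=b\theta$ is an oriented orthonormal coframe. The dual vector fields $e_1,e_2,e_3$ are divergence-free, $e_3=\partial_t/b$ is a Killing field, and $[e_1,e_2]=-\partial_t$. Moreover,
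\begin{equation}\label{invariant}
\ast de^3=b\,e^3,\qquad\ast de^1=-b^{-1}e^1.
\end{equation}
To show that these eigenvalues are the closest to zero, we first estimate the spectrum on functions.

\begin{lemma}\label{functions}
Every non-zero eigenvalue $\lambda$ of the Laplacian on functions on $(Y,g_b)$ is at least $1+b^{-2}$.
\end{lemma}
\begin{proof}
We may take a complex eigenfunction $f$ with $\partial_tf=ilf$, where $l\in\Z$. Expanding the inequalities $\|(e_1\pm ie_2)f\|^2\geq0$ and using the commutator gives $\|e_1f\|^2+\|e_2f\|^2\geq|l|\,\|f\|^2$. Thus $\lambda\geq|l|+l^2b^{-2}$, which settles the case $l\neq0$.

If $l=0$, then $f$ descends to $O$, which is the double of a triangle $T$ with angles $\pi/2,\pi/3,\pi/7$. So $\lambda$ is a Dirichlet eigenvalue or a non-zero Neumann eigenvalue of $T$. The hypotenuse $c$ satisfies $\cosh^2c=\frac13\cot^2(\pi/7)<\frac32$. Place the vertex of angle $\pi/7$ at the center of the Klein model. Then $T$ is a Euclidean right triangle of diameter $r=\tanh c$, with $r^2<1/3$, contained in the disk of radius $r$ about the center.

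On this disk, the hyperbolic area form is at most $(1-r^2)^{-3/2}$ times the Euclidean one, and the hyperbolic Dirichlet integral is at least $(1-r^2)^{1/2}$ times the Euclidean one. The first non-zero Euclidean Neumann eigenvalue of a convex plane domain of diameter $r$ is at least $\pi^2/r^2$ \cite{PW}. So is the first Dirichlet eigenvalue, because the domain lies in a strip of width $r$. By the min-max principle,
\begin{equation*}
\lambda\geq(1-r^2)^2\frac{\pi^2}{r^2}>\frac{4\pi^2}{3}>10\geq1+b^{-2}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Suppose that $\ast d\alpha=\mu\alpha$, with $\alpha\neq0$, $\mu\neq0$ and $-1/b<\mu<b$. As is usual in the presence of a Killing field (compare \cite{PS}), we consider $f=\langle\alpha,e^3\rangle$. We have
\begin{equation*}
\nabla^*\nabla\alpha=\mu^2\alpha-\mathrm{Ric}(\alpha),\qquad\nabla^*\nabla e^3=\mathrm{Ric}(e^3),\qquad2\langle\nabla\alpha,\nabla e^3\rangle=\langle d\alpha,de^3\rangle=\mu bf.
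\end{equation*}
The first identity is Bochner's formula, and the other two hold because $e_3$ is Killing. Therefore
\begin{equation*}
\Delta f=\mu(\mu-b)f.
\end{equation*}
The number $\mu(\mu-b)$ is negative if $\mu>0$, and lies in $(0,1+b^{-2})$ if $\mu<0$. By Lemma \ref{functions}, $f=0$.

On forms orthogonal to $e^3$, the operator $J=\iota_{e_3}\ast$ satisfies $J^2=-1$ and commutes with the Lie derivative $\mathcal{L}$ along $\partial_t$. Cartan's formula gives $\mathcal{L}\alpha=b\mu J\alpha$, so $\mathcal{L}^2\alpha=-(b\mu)^2\alpha$. The flow of $\partial_t$ is $2\pi$-periodic, hence $b\mu$ is an integer. This is impossible, since $b\mu\neq0$ and $-1<b\mu<b^2\leq1$. In view of \eqref{invariant}, $\mu_+=b$ and $\mu_-=1/b$.

The universal cover is $\mathbb{H}^2\times\R$, with volume form $b\,y^{-2}dx\,dy\,dt$. A path of length $R$ projects to a path of length at most $R$ in $\mathbb{H}^2$, and it changes $t$ by at most $(1+1/b)R$. Balls therefore have volume $O(Re^R)$, and $h\leq1$. Theorem \ref{Thm1} gives $h\geq1$.

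For $b=1$ we obtain $\lambda_1^*=1=h^2$. For $n\geq5$, take the product of $(Y,g_1)$ with a small round sphere $S^{n-3}$. This does not change the fundamental group or the entropy. If the sphere is small enough, separation of variables shows that every $1$-eigenform with eigenvalue at most $1$ is pulled back from $Y$. So again $\lambda_1^*=1=h^2$.
\end{proof}

\subsection{Small hyperbolic manifolds.}
The trace formula computations in \cite[\S4.2]{LL} give $\lambda_1^*>4$ for the manifolds labeled
\begin{equation*}
0,\ 2,\ 3,\ 8,\ 14,\ 15,\ 25,\ 31,\ 39,\ 44
\end{equation*}
in the Hodgson-Weeks census. Those computations rely on length spectra from SnapPy that were not certified by interval arithmetic. Granting them, Theorem \ref{Thm3} shows that none of these ten groups is left-orderable. Orderability in the census has been studied extensively in \cite{CD} and \cite{Dun}, and we do not claim these examples as new. Their interest here is that the conclusion follows from the volume and finitely many complex lengths, with no reference to a presentation.

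\section{Scope of the method and open questions}\label{scope}

\subsection{The constant for hyperbolic metrics.}
Our argument says nothing about orderability when $2<\mu_+\mu_-\leq4$. For instance, the bound $\lambda_1^*>2$ proved in \cite{LL2} for the Seifert-Weber space is not enough to apply Theorem \ref{Thm3}(a). Theorem \ref{Thm2} shows that an improvement has to use more about the metric than its entropy.

\begin{quest}
What is the supremum of $\mu_+\mu_-$ over hyperbolic rational homology spheres with left-orderable fundamental group?
\end{quest}

The criterion also fails in the presence of a very short geodesic. In cylindrical coordinates on a tube of large radius, there are compactly supported coclosed forms $f(r)dt$ with small Rayleigh quotient \cite[\S5]{LL}. These satisfy $\alpha\wedge d\alpha=0$, so Lemma \ref{rayleigh} shows that $\mu_+\mu_-$ is small.

\subsection{Floer homology and entropy.}
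Theorem \ref{Thm3}(b) depends on the curvature through the Bochner and Lichnerowicz formulas. In light of Theorem \ref{Thm1}, the $L$-space conjecture predicts a vanishing theorem in which curvature plays no role.

\begin{quest}
Suppose that an irreducible rational homology three-sphere has a metric with $\mu_+\mu_->h^2$. Must it be an $L$-space?
\end{quest}

\appendix

\section{Proof of Proposition \ref{frobenius}}\label{local}

The functions $\varphi_\gamma$ are only continuous, so we cannot differentiate \eqref{section} directly. Instead, we choose a local coordinate on the fiber in which they all become Lipschitz.

We use the following chain rule \cite{MM}. If $\tau\in W^{1,2}_{\mathrm{loc}}$ is real-valued and $N\subset\R$ has measure zero, then $d\tau=0$ almost everywhere on $\tau^{-1}(N)$. If $\psi$ is Lipschitz, then $\psi\circ\tau\in W^{1,2}_{\mathrm{loc}}$ and $d(\psi\circ\tau)=\psi'(\tau)d\tau$ almost everywhere, the product being read as zero where $d\tau=0$.

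\begin{proof}
Let $U\subset\wM$ be a small ball of radius $\delta$ about a point $x_0$. Since $|d\log k_\gamma|\leq s$,
\begin{equation}\label{harnack}
e^{-s\delta}k_\gamma(x_0)\leq k_\gamma(x)\leq e^{s\delta}k_\gamma(x_0)\qquad\text{for }x\in U,\ \gamma\in\Gamma.
\end{equation}
Let $P=F(x_0,\cdot):\overline{\R}\to[0,Z(x_0)]$, and set
\begin{equation*}
\tau=P\circ\sigma,\qquad\psi_\gamma=\varphi_\gamma\circ P^{-1}.
\end{equation*}

We first check that $\tau\in W^{1,2}_{\mathrm{loc}}(U)$. For $x,x'\in U$, the differences $\varphi_\gamma(\sigma(x))-\varphi_\gamma(\sigma(x'))$ all have the same sign. So \eqref{harnack}, \eqref{section} and the bound $|d_xF|\leq s\max Z$ give
\begin{align*}
|\tau(x)-\tau(x')|&\leq e^{s\delta}\,|F(x,\sigma(x))-F(x,\sigma(x'))|\\
&\leq e^{s\delta}\big(|u(x)-u(x')|+s\max Z\cdot d(x,x')\big).
\end{align*}
Since $u\in W^{1,2}$, the difference quotients of $\tau$ in a chart are locally bounded in $L^2$, as required.

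The functions $\psi_\gamma$ are increasing, and $\sum k_\gamma(x_0)\psi_\gamma(v)=v$. Hence each $\psi_\gamma$ is Lipschitz, with constant $1/k_\gamma(x_0)$. By monotone convergence, $\sum k_\gamma(x_0)\psi'_\gamma$ has integral $|I|$ over every subinterval $I$ of $[0,Z(x_0)]$. Thus there is a Borel null set $N$ outside which all the $\psi_\gamma$ are differentiable and this sum equals $1$. Define $c_\gamma=\psi'_\gamma(\tau)$ where $\tau\notin N$, and $c_\gamma=1/Z(x_0)$ where $\tau\in N$. With $y_\gamma=\psi_\gamma\circ\tau=\varphi_\gamma\circ\sigma$, the chain rule gives
\begin{equation*}
dy_\gamma=c_\gamma\,d\tau,\qquad c_\gamma\geq0,\qquad\sum_\gamma c_\gamma k_\gamma(x_0)=1.
\end{equation*}
By \eqref{harnack}, the function $f=\sum c_\gamma k_\gamma$ takes values in $[e^{-s\delta},e^{s\delta}]$. Also $\sum c_\gamma|dk_\gamma|\leq sf$.

These bounds show, by dominated convergence, that all the series below converge in $L^2_{\mathrm{loc}}(U)$, so that we may differentiate them termwise as distributions. From $u=\sum k_\gamma y_\gamma$ we obtain
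\begin{equation*}
du=\sum_\gamma y_\gamma\,dk_\gamma+\sum_\gamma k_\gamma\,dy_\gamma.
\end{equation*}
The first sum is $a(\cdot,u)$. Therefore
\begin{equation}\label{alphalocal}
\alpha=\sum_\gamma k_\gamma\,dy_\gamma=f\,d\tau.
\end{equation}
Differentiating again,
\begin{equation*}
d\alpha=\sum_\gamma dk_\gamma\wedge dy_\gamma=\omega_U\wedge\alpha,\qquad\text{where }\omega_U=\frac1f\sum_\gamma c_\gamma\,dk_\gamma,
\end{equation*}
and $|\omega_U|\leq s$.

Now cover $M$ by finitely many such balls, each projecting injectively, and choose a measurable partition of $M$ subordinate to this cover. Taking $\omega=\omega_U$ on the piece assigned to $U$ proves (i). If $\alpha=0$, then $d\tau=0$ by \eqref{alphalocal}, so the continuous map $\sigma$ is constant on every such ball. Since $\wM$ is connected, (ii) follows.
\end{proof}

\end{document}
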